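\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=cyan,linkcolor=blue]{hyperref}

\newcommand{\ep}{\epsilon}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Effective quasi-isometric models]{Effective quasi-isometric models for doubly degenerate hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

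\begin{abstract}
We associate to a pair of ending laminations on a closed surface $S$ a metric graph defined in terms of intersection numbers. We prove that it is equivariantly quasi-isometric, with constant $\exp(c|\chi(S)|^3)$, to the universal cover of every doubly degenerate hyperbolic 3-manifold with those ending laminations. Here $c$ is universal and computable. This is an effective version, at the level of quasi-isometries, of the model theorem of Minsky and of Brock, Canary, and Minsky. It estimates from both sides the length of every closed geodesic, also in closed manifolds fibering over the circle, and it gives a short new proof of the Ending Lamination Theorem in the doubly degenerate case.
\end{abstract}

\maketitle

\section{Introduction}

This article is about recovering, with an explicit error, the whole coarse geometry of a hyperbolic 3-manifold $Q$ diffeomorphic to $S\times\RR$ from its end invariants. Throughout, $S$ is a closed orientable surface of genus at least 2. We assume that $Q$ is {\em doubly degenerate}, that is, it has no cusps and both its ends are geometrically infinite. The end invariants are then two minimal filling laminations $\nu^-,\nu^+$ on $S$.

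Minsky \cite{M10} and Brock, Canary, and Minsky \cite{BCM} proved that $Q$ is bilipschitz to a model built from $\nu^-,\nu^+$, and deduced Thurston's Ending Lamination Conjecture. Other approaches are due to Bowditch \cite{Bow}, Rees \cite{Rees}, and Soma \cite{Soma}. The bilipschitz constant depends only on $S$, but it is produced by compactness arguments, such as uniform injectivity of pleated surfaces and passage to geometric limits.

Several parts of the theory have since been made effective. These include cusp geometry (Futer and Schleimer \cite{FS}), the comparison with distance in the curve graph (Aougab, Patel, and Taylor \cite{APT}), and drilling and filling (Futer, Purcell, and Schleimer \cite{FPS}). Viaggi \cite{V} proved, with constants polynomial in $|\chi(S)|$, Minsky's theorem \cite{M00} that a non-annular subsurface with large projection has short boundary, and pointed to the broader program of making the whole correspondence effective. These results control particular curves or particular invariants. To our knowledge, no explicit constant for a model of the entire manifold has appeared for any closed surface. We provide one.

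The model is built from a higher genus analog of the convergents of a continued fraction. Choose transverse measures $\mu^-,\mu^+$ on $\nu^-,\nu^+$. A simple closed curve $\beta$ is a {\em $K$-pivot} if every closed curve $\gamma$ that crosses it satisfies
\[
\frac{i(\gamma,\mu^-)}{i(\beta,\mu^-)}+\frac{i(\gamma,\mu^+)}{i(\beta,\mu^+)}\ge\frac1K.
\]
We take $K$ to be a universal multiple of $|\chi(S)|$. Triples of pivots in $\pi_1(S)$ are the vertices of a graph $\G$. The model $\X=\X(\mu^-,\mu^+)$ is obtained from $\G$ by attaching combinatorial Margulis tubes and adding edges whose lengths are given by translation lengths in $\G$ (Definitions \ref{dfn:graph} and \ref{dfn:model}). It carries an isometric action of $\pi_1(S)$, and its definition involves no hyperbolic geometry. We write $\ell_\X(\gamma)=\lim_n d_\X(x,\gamma^nx)/n$.

\begin{thmA}
\label{thm:A}
There is a constant $c>0$ with the following property. Let $S$ be a closed orientable surface of genus at least 2 and set $E=\exp(c|\chi(S)|^3)$. Let $Q=\HH/\pi_1(S)$ be doubly degenerate and let $\mu^-,\mu^+$ be any transverse measures on its ending laminations. Then there is a $\pi_1(S)$-equivariant map $F:\X(\mu^-,\mu^+)\to\HH$ with $c|\chi(S)|^3$-dense image such that, for all $x,y$,
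\[
\frac1E\,d_\X(x,y)-1\le d(F(x),F(y))\le E\,d_\X(x,y).
\]
In particular, every $\gamma\in\pi_1(S)$, simple or not, satisfies
\[
\frac1E\,\ell_\X(\gamma)\le\ell_Q(\gamma)\le E\,\ell_\X(\gamma).
\]
\end{thmA}

The constant $c$ is computable. It comes from hyperbolic trigonometry, a Margulis constant, and two finite combinatorial checks on surfaces of Euler characteristic at least $-2$. We have not worked out its numerical value.

Theorem \ref{thm:A} has three limitations. The map $F$ is a quasi-isometry from a graph, whereas \cite{BCM} gives a bilipschitz homeomorphism from a manifold. We treat only doubly degenerate manifolds with closed fiber. Finally, the constant is exponential in $|\chi(S)|^3$, so the theorem does not supersede the polynomial bounds of \cite{V} for the curves to which those apply.

The proof does not use the earlier model theorems, the geometry of the curve graph, hierarchies, or uniform injectivity. From the theory of degenerate ends it uses only the definition and basic properties of ending laminations, due to Thurston and Bonahon. Together with Sullivan's rigidity theorem, it therefore gives a new proof of the following case of the Ending Lamination Theorem.

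\begin{cor*}[\cite{M10,BCM}]
Two doubly degenerate hyperbolic structures on $S\times\RR$ with the same ending laminations differ by an isometry homotopic to the identity.
\end{cor*}

The model is natural under mapping classes, so it also describes closed hyperbolic 3-manifolds fibering over the circle. If $M$ has fiber $S$, and $\mu^-,\mu^+$ are the invariant measured laminations of the monodromy, then the whole group $\pi_1(M)$ acts on $\X(\mu^-,\mu^+)$.

\begin{thmA}
\label{thm:B}
There is a constant $c>0$ with the following property. Let $M$ be a closed orientable hyperbolic 3-manifold fibering over the circle with fiber $S$, and set $E=\exp(c|\chi(S)|^3)$. Then $\X/\pi_1(M)$ has finitely many vertices, and for every non-trivial $\gamma\in\pi_1(M)$ we have
\[
\frac1E\le\frac{\ell_M(\gamma)}{\ell_\X(\gamma)}\le E,\qquad
\frac1E\le\frac{1+{\rm diam}(M)}{1+{\rm diam}(\X/\pi_1(M))}\le E.
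\]
\end{thmA}

\subsection*{On the proof}
There are two ingredients.

The first is an a priori bound: every pivot has length $O(|\chi(S)|^3)$ in $Q$ (Corollary \ref{cor:apriori}). The corresponding statement for hierarchies is the core of \cite{M10}. We place a random round circle in $\HH$ and count the lifts of the geodesic $\beta^*$ that it links. On average this number is proportional to the length of $\beta$. When $\beta$ is a pivot, it is bounded by a weighted count of the intersections of the circle with two surfaces and two annuli of controlled area. The use of annuli of controlled area to bound intersection numbers goes back to Thurston \cite{ThuNotes} and Bonahon \cite{Bo86}, and such annuli are also central in \cite{V}.

The second is path lifting (Theorem \ref{thm:lift}). A path of pants decompositions made of pivots gives a degree one map from a manifold made of blocks to $Q$, as in \cite{M10}. The hard part of \cite{BCM} is to deform such a map to an embedding, and we avoid this step. Because the degree is not zero, the preimage of a path contains a connected set running over the whole path. By a packing argument like the one in Brock's volume estimate \cite{Brock}, this set involves few vertices of $\G$. Hence $\G$ and the thick part of $Q$ have comparable length spectra, however the map folds. Distances between thick points are determined by the length spectrum, and the additional edges of $\X$ record exactly this.

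\subsection*{Organization of the article}
Sections \ref{sec:pivots} and \ref{sec:model} take place on the surface: we study pivots and define the model. Section \ref{sec:3d} collects the hyperbolic geometry that we need. The two ingredients are established in Sections \ref{sec:apriori} and \ref{sec:lift}. They are combined in Section \ref{sec:proofA} to prove Theorem \ref{thm:A} and its corollary. Section \ref{sec:proofB} deals with fibered manifolds.

We write $\Gamma=\pi_1(S)$ and $\chi=|\chi(S)|$. The letter $C$ and the notation $O(\cdot)$ always refer to universal computable constants, which may change from line to line.

\section{Pivots}
\label{sec:pivots}

We need two properties of pivots.
\begin{itemize}
\item Lifts of a pivot that are combinatorially far apart are separated by a definite amount of one of the two laminations (Lemma \ref{lem:separation}).
\item There is a path of pants decompositions from $\nu^-$ to $\nu^+$ made of pivots (Proposition \ref{pro:path}).
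\end{itemize}

Fix a reference hyperbolic metric on $S$ and represent curves by geodesics. For a simple closed curve $\alpha$, let $T_\alpha$ be the tree dual to its lifts in $\tilde S$. An element $\gamma\in\Gamma$ has translation length $i(\gamma,\alpha)$ on $T_\alpha$.

A sequence of simple closed curves $\alpha_n$ {\em converges} to a minimal filling lamination $\nu$ if all its accumulation points in $\mathcal{PML}(S)$ are supported on $\nu$. This happens if $i(\alpha_n,\mu)\to0$ for a transverse measure $\mu$ on $\nu$. If $\alpha_n$ converges to $\nu$, so does any sequence $\alpha'_n$ with $i(\alpha_n,\alpha_n')=0$. In this section and the next, $\nu^-,\nu^+$ are distinct minimal filling laminations with transverse measures $\mu^-,\mu^+$.

\subsection{Definition and separation}
The name in the next definition is borrowed from Minsky's work on punctured torus groups \cite{M99}. The inequality is in the spirit of Rafi's collar lemma for flat metrics \cite{Rafi}.

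\begin{dfn}[Pivot]
Let $\lambda^-,\lambda^+$ be measured laminations and let $K\ge1$. A simple closed curve $\beta$ is a {\em $K$-pivot} for $(\lambda^-,\lambda^+)$ if $i(\beta,\lambda^\pm)>0$ and
\begin{equation}
\label{eq:pivot}
\frac{i(\gamma,\lambda^-)}{i(\beta,\lambda^-)}+\frac{i(\gamma,\lambda^+)}{i(\beta,\lambda^+)}\ge\frac1K
\end{equation}
for every closed curve $\gamma$, simple or not, with $i(\gamma,\beta)>0$. The condition does not change when $\lambda^-$ or $\lambda^+$ is rescaled.
\end{dfn}

\begin{lem}
\label{lem:open}
Let $\beta$ be a $K$-pivot for $(\mu^-,\mu^+)$ and let $\alpha_n^\pm$ be simple closed curves converging projectively to $\mu^\pm$. Then $\beta$ is a $2K$-pivot for $(\alpha_n^-,\alpha_n^+)$ for all large $n$.
\end{lem}

\begin{proof}
For these pairs, the left side of \eqref{eq:pivot} is $i(\gamma,\sigma)$ and $i(\gamma,\sigma_n)$ respectively, where $\sigma_n\to\sigma$ are geodesic currents. Every geodesic crosses $\nu^-$ or $\nu^+$, so $i(\cdot,\sigma)$ is positive on the compact set of currents of length one. The intersection form is continuous \cite{Bo88}. Hence $i(\cdot,\sigma_n)\ge i(\cdot,\sigma)/2$ for large $n$.
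\end{proof}

\begin{lem}
\label{lem:separation}
Let $\beta$ be a $K$-pivot for a pair of simple closed curves $(\alpha^-,\alpha^+)$. Set
\[
n^\pm=i(\alpha^\pm,\beta),\qquad\eta=\frac1{7K},\qquad k=2\lceil14K\rceil^2+1.
\]
Let $\lambda_0,\dots,\lambda_k$ be lifts of $\beta$ dual to consecutive edges of a geodesic in $T_\beta$. Then, for at least one of the two signs, more than $\eta n^\pm$ lifts of $\alpha^\pm$ separate $\lambda_0$ from $\lambda_k$.
\end{lem}

\begin{proof}
Let $T^\pm$ be the tree $T_{\alpha^\pm}$ with edges of length $1/n^\pm$. A lift $\lambda$ of $\beta$ traces a line $\lambda^\pm\subset T^\pm$, along which a generator of its stabilizer translates by 1. Suppose that the conclusion fails. Then there are vertices $z^\pm\in\lambda_0^\pm$ with $d(z^\pm,\lambda_k^\pm)\le\eta$. A lift of $\alpha^\pm$ that separates $z^\pm$ from $\lambda_i$ also separates it from $\lambda_k$. So $d(z^\pm,\lambda_i^\pm)\le\eta$ for all $i$.

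Fix a lift $\lambda$ of $\beta$ and a generator $b$ of its stabilizer. In each of the two arcs of $\partial\tilde S-\partial\lambda$ fix an interval $J=[\zeta,b^2\zeta]$, where $\zeta$ is not an endpoint of a lift of $\alpha^\pm$. The lifts of $\alpha^\pm$ that cross $\lambda$ and have an endpoint in $J$ form a segment $I_J^\pm\subset\lambda^\pm$ of length 2.

For $1\le i\le k$ choose $g_i\in\Gamma$ with $g_i\lambda=\lambda_i$. The lift $g_i^{-1}\lambda_0$ does not cross its translate under $b$. So, after multiplying $g_i$ on the right by a power of $b$, both its endpoints lie in one of the two intervals $J$. A lift of $\alpha^\pm$ that crosses $\lambda$ and has no endpoint in $J$ has both $g_i^{-1}\lambda_0$ and $I_J^\pm$ on the same side. Thus the projection of $g_i^{-1}z^\pm$ to $\lambda^\pm$ lies in $I_J^\pm$. It is at distance at most $\eta$ from $g_i^{-1}z^\pm$.

Cut each $I_J^\pm$ into $\lceil2/\eta\rceil$ pieces of length at most $\eta$. By the choice of $k$, two indices $i<j$ give the same interval $J$ and the same piece in both trees. Then $\gamma=g_jg_i^{-1}$ moves $z^\pm$ by at most $3\eta$, so $i(\gamma,\alpha^\pm)/n^\pm\le3\eta$ for both signs. Moreover, $\gamma$ takes the side of $\lambda_i$ containing $\lambda_0$ to the side of $\lambda_j$ containing $\lambda_0$, which is strictly larger. So $\gamma$ is hyperbolic on $T_\beta$ and $i(\gamma,\beta)>0$. Now \eqref{eq:pivot} gives $1/K\le6\eta$, a contradiction.
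\end{proof}

\subsection{Pants paths}
An {\em elementary move} on a pants decomposition exchanges two curves that are adjacent in the Farey graph of a one-holed torus or a four-holed sphere. We call the two curves that form a Farey triangle with them the {\em completions} of the move.

\begin{pro}
\label{pro:path}
There is a universal constant $K_0$ such that every pair $(\mu^-,\mu^+)$ admits a sequence of pants decompositions $(P_j)_{j\in\mathbb Z}$ with the following properties.
\begin{enumerate}
\item $P_j$ and $P_{j+1}$ differ by an elementary move.
\item The curves of every $P_j$ and the completions of every move are $K_0\chi$-pivots.
\item Any sequence of curves $\beta_j\in P_j$ converges to $\nu^\pm$ as $j\to\pm\infty$. In particular, each curve belongs to only finitely many $P_j$.
\end{enumerate}
\end{pro}

\begin{proof}
We adapt the construction of Hatcher and Thurston \cite{HT} to flat metrics. Let $q_t$ be the singular flat metric whose two measured foliations are $e^t\mu^+$ and $e^{-t}\mu^-$ (see \cite{GM}). Its area, its set $Z$ of singular points, and its saddle connections do not depend on $t$. The length $|\gamma|_t$ of a geodesic representative of a closed curve satisfies
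\[
\max\{e^ti(\gamma,\mu^+),e^{-t}i(\gamma,\mu^-)\}\le|\gamma|_t\le e^ti(\gamma,\mu^+)+e^{-t}i(\gamma,\mu^-).
\]
Call a simple closed curve $\beta$ {\em $t$-minimal} if $|\beta|_t\le K_0\chi|\gamma|_t$ whenever $i(\gamma,\beta)>0$. By the displayed inequalities, $|\gamma|_t/|\beta|_t$ is at most the left side of \eqref{eq:pivot}. So $t$-minimal curves are $K_0\chi$-pivots.

{\bf Critical edges}. A saddle connection is {\em critical} at time $t$ if it is not homotopic, relative to its endpoints, to a concatenation of strictly shorter saddle connections. By induction on length, a closed curve with $|\gamma|_t<m$ is homotopic into the union of the critical edges shorter than $m$.

Two critical edges do not cross. Indeed, suppose that lifts $[a,b]$ and $[a',b']$ cross at a regular point $o$, and that $[o,b]$ is the shortest of the four segments at $o$. Then $d(a',b)<d(a',o)+d(o,b)\le d(a',b')$, and likewise $d(b,b')<d(a',b')$. So $[a',b']$ is not critical.

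Thus the critical edges form an embedded graph $G_t$ with vertex set $Z$. Its complementary regions are disks, because every closed curve is homotopic into it. Any embedded graph of saddle connections has at most $3(|Z|+\chi)\le9\chi$ edges.

A saddle connection longer than $2\,{\rm diam}(q_t)$ is not critical, as one sees by joining its midpoint to a nearest singular point. Also, being non-critical is an open condition in $t$. Hence $G_s\subset G_t$ for all $s$ close enough to $t$.

{\bf Ordered graphs}. A {\em $t$-ordered graph} is an embedded graph $G\supset G_t$ of saddle connections, with an enumeration $e_1,\dots,e_n$ of its edges in which each edge comes after all the strictly shorter critical edges. Let $N_0\subset N_1\subset\dots\subset N_n$ be nested regular neighborhoods of the graphs $Z\cup e_1\cup\dots\cup e_k$. The curves of $\bigcup_k\partial N_k$ cut $S$ into disks, annuli, and pairs of pants. So the essential ones form, up to isotopy, a pants decomposition of $S$. Let $\mathcal P_t$ be the set of decompositions obtained in this way.

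Let $m_k=\max_{i\le k}|e_i|_t$. A closed curve shorter than $m_k$ is homotopic into $N_{k-1}$, so it does not cross $\partial N_k$. The components of $\partial N_k$ have length at most $18\chi m_k$. Hence all curves of the decomposition are $t$-minimal, provided $K_0\ge18$.

{\bf Transpositions}. Suppose that two $t$-orderings of $G$ differ by exchanging $e_k$ and $e_{k+1}$. In one of them, a longest edge among $e_1,\dots,e_{k+1}$ occupies a position at most $k$. So closed curves shorter than $m_{k+1}$ are homotopic into $N_{k-1}$, and they cross no curve contained in $N_{k+1}-N_{k-1}$.

The surface $N_{k+1}-{\rm int}(N_{k-1})$ is a collar of $\partial N_{k-1}$ with two bands attached. If the bands lie in different components, the two decompositions agree. Otherwise they lie in a component $W$ with Euler characteristic $-2$, and the two orderings give two pants decompositions of $W$. Up to homeomorphism there are finitely many configurations of at most three circles with two bands. For each configuration choose, once and for all, a sequence of elementary moves in $W$ between the two decompositions (see \cite{HT,Hat}). The curves and completions of this sequence run a universally bounded number of times over the bands and over the arcs of $\partial N_{k-1}$ between their feet. So they have length at most $C\chi m_{k+1}$. We fix $K_0\ge 18$ at least as large as this $C$. Then those of them that are essential in $S$ are $t$-minimal.

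Consider one of these moves, supported in $Y\subset W$. If all of $\partial Y$ is essential in $S$, it is an elementary move in $S$. Otherwise the exchanged curves are inessential in $S$ or isotopic into $\partial Y$, and the decomposition of $S$ does not change.

{\bf Varying the time}. The $t$-orderings of $G$ are the linear extensions of a partial order, so any two are related by transpositions as above. Non-critical edges can be placed last, and there they contribute only inessential curves. Hence any two elements of $\mathcal P_t$ are joined by elementary moves in which all curves and completions are $t$-minimal.

For $s$ close to $t$, enumerating $G_t$ by non-decreasing $s$-length gives a graph that is both $s$-ordered and $t$-ordered. So $\mathcal P_s\cap\mathcal P_t\ne\emptyset$. Covering each interval $[m,m+1]$, $m\in\mathbb Z$, by finitely many short neighborhoods of this kind, we get a sequence $(P_j)$ and times $t_j\to\pm\infty$ such that the curves of $P_j$ are $t_j$-minimal. It satisfies (1) and (2), except that consecutive terms may coincide.

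{\bf Convergence}. Let $\gamma_t$ be a shortest simple closed curve for $q_t$. Its length is bounded independently of $t$, because the area is constant. A $t$-minimal curve is either disjoint from $\gamma_t$ or has bounded $t$-length. Curves of bounded $t$-length satisfy $i(\cdot,\mu^\pm)\to0$ as $t\to\pm\infty$. This proves (3). In particular, the sequence remains bi-infinite after we delete consecutive repetitions.
\end{proof}

\section{The model}
\label{sec:model}

In this section we define $\G$ and $\X$, and we relate $\G$ to the block decomposition given by a pants path. From now on a {\em pivot} is a $K_0\chi$-pivot for $(\mu^-,\mu^+)$, or an element of $\Gamma$ representing one. Such elements are primitive. The definitions involve a universal integer $r$, which is fixed in Lemma \ref{lem:labels}.

\subsection{The pivot graph and its tubes}

\begin{dfn}[Pivot Graph]
\label{dfn:graph}
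A vertex of $\G$ is a triple $x=(u_1,u_2,u_3)\in\Gamma^3$ that generates a non-abelian subgroup and such that each of the elements $u_i$ and $u_iu_j$ ($i<j$) is trivial or a pivot. Let $B(x)\subset\Gamma$ be the set of words of length at most $r$ in the $u_i^{\pm1}$. Two vertices $x\neq y$ are joined by an edge of length 1 if $B(x)\cap B(y)$ contains two non-commuting elements.
\end{dfn}

The group $\Gamma$ acts on $\G$ by conjugation, freely on the vertices. We do not assume that $\G$ is connected, and we allow $d_\G=\infty$. For $\gamma\in\Gamma$ and vertices $x=(u_i)$, $y=(v_j)$, we set
\[
\ell_\G(\gamma)=\inf_{z\in\G,\ n\ge1}\frac{d_\G(z,\gamma^nz)}n,\qquad
\rho(x,y)=1+\max_{i,j}\ell_\G(u_iv_j).
\]
For a pivot $g$, let $\V(g)$ be the set of vertices $x$ with $g\in B(x)$, and let $N(g)$ be the number of $\langle g\rangle$-orbits in $\V(g)$. We set
\[
R(g)=\max\left\{0,\ \log\frac{N(g)}{\ell_\G(g)}\right\}.
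\]
We will see that $\ell_\G$, $\rho$, $N$, and $R$ are finite when $\nu^\pm$ are the ending laminations of a doubly degenerate manifold. The tubes in the next definition are truncated versions of the combinatorial horoballs of Groves and Manning \cite{GrM}.

\begin{dfn}[Model]
\label{dfn:model}
The vertices of $\X$ are those of $\G$, together with the symbols $(x,g,s)$ where $g$ is a pivot, $x\in\V(g)$, and $s$ is an integer with $0\le s\le R(g)$. We identify $(x,g,s)=(x,g^{-1},s)$ and $(x,g,0)=x$. Set
\[
\delta_s(x,y)=\min\{\rho(x,y),\ 1+e^{-s}d_\G(x,y)\}.
\]
The edges of $\X$ are the following.
\begin{itemize}
\item Any two vertices $x,y$ of $\G$ are joined by an edge of length $\delta_0(x,y)$.
\item The vertices $(x,g,s)$ and $(y,g,s)$ are joined by an edge of length $\delta_s(x,y)$.
\item The vertices $(x,g,s)$ and $(x,g,s+1)$ are joined by an edge of length 1.
\end{itemize}
We regard $\X$ as its set of vertices, with the path metric $d_\X$.
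\end{dfn}

\subsection{Blocks}
Let $(P_j)$ be as in Proposition \ref{pro:path} and let $\MM=S\times\RR$. Choose collars $A_\beta$ of the simple closed geodesics so that disjoint geodesics have disjoint collars. For every curve $\beta$ and every maximal interval $[j_0,j_1]$ of indices with $\beta\in P_j$, consider the solid torus $A_\beta\times[j_0-\frac13,j_1+\frac13]$. These solid tori are disjoint, and a curve may give several of them. Let $\MM_0$ be the complement of their interiors. Its preimage $\tilde\MM_0$ in $\tilde\MM=\tilde S\times\RR$ is connected.

\begin{lem}
\label{lem:labels}
For a universal choice of $r$, the following holds. There are a triangulation of $\MM_0$ and a $\Gamma$-equivariant labeling of the vertices of $\tilde\MM_0$ by vertices of $\G$ such that:
\begin{enumerate}
\item The labels of a simplex are pairwise equal or adjacent in $\G$.
\item The labels on the boundary of a lifted solid torus with stabilizer $\langle g\rangle$ lie in $\V(g)$.
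\end{enumerate}
\end{lem}

\begin{proof}
Cut $\MM_0$ along one horizontal copy of each pair of pants, for each maximal interval during which it occurs. As in \cite{M10} (see also \cite{Agol}), the pieces are {\em blocks}, one for each move. If the move exchanges $\beta,\beta'$ in $Y$, its block is $Y\times[-1,1]$ with trenches removed along $\beta\times\{-1\}$ and $\beta'\times\{1\}$. So there are two standard blocks. The boundary of a block consists of gluing pants and of annuli lying on the solid tori.

Fix a triangulation of a pair of pants that is invariant under its symmetry group of order 12. Fix triangulations of the two standard blocks that induce this one on each gluing pants, and such that each simplex meets the union of the gluing pants in at most one face. Every homeomorphism of a pair of pants is isotopic to a symmetry. So we may take all gluings to be simplicial.

In each standard block fix a basepoint and a generating triple $(u_1,u_2,u_3)$ as follows. If $Y$ is a one-holed torus, $u_1,u_2$ represent $\beta,\beta'$ and $u_3=1$. If $Y$ is a four-holed sphere, the $u_i$ are standard loops around three boundary components, with $u_1u_2$ and $u_2u_3$ representing $\beta$ and $\beta'$. The remaining product, $u_1u_2$ in the first case and $u_1u_3$ in the second, is a completion of the move. By Proposition \ref{pro:path}, these triples give vertices of $\G$.

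Fix also a path from the basepoint to every vertex of the standard block. Transporting the triple along these paths assigns a vertex of $\G$ to every vertex of every lifted block. On a gluing pants we use the label coming from the block below it.

Choose $r$ so that, in the two standard blocks, the following elements are words of length at most $r$ in the triple transported to a vertex $\xi$:
\begin{itemize}
\item the entries of the triples transported to the neighbors of $\xi$;
\item a fixed pair of generators of a gluing pants, transported to $\xi$ from a vertex of that pants which is equal or adjacent to $\xi$;
\item the core of a boundary annulus containing $\xi$.
\end{itemize}
This is a finite list of conditions. The first gives (1) for two labels coming from the same block, the second gives (1) across a gluing pants, and the third gives (2).
\end{proof}

\section{Geometry of hyperbolic 3-manifolds}
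\label{sec:3d}

This section collects standard facts, with attention to the constants. They concern:
\begin{itemize}
\item the ends of $Q$ (Theorem \ref{thm:ends});
\item Margulis tubes (Lemma \ref{lem:tubes});
\item points moved little by several elements (Lemma \ref{lem:displacement}).
\end{itemize}
From now on $Q=\HH/\Gamma$ is doubly degenerate. All non-trivial elements of $\Gamma$ are loxodromic. Two of them commute if and only if they have the same axis, and otherwise they have no common fixed point at infinity. We write $\ell=\ell_Q$ for translation length and $\gamma^*$ for the geodesic representative of $\gamma$.

\subsection{Ends}

\begin{thm}[{Thurston \cite{ThuNotes}, Bonahon \cite{Bo86}; see \cite[Section 2.2]{M10}}]
\label{thm:ends}
The manifold $Q$ is homeomorphic to $S\times\RR$. There are distinct minimal filling laminations $\nu^-,\nu^+$, its ending laminations, with the following property. If simple closed curves $\alpha_n$ converge to $\nu^+$ (resp. $\nu^-$), then the geodesics $\alpha_n^*$ exit the positive (resp. negative) end of $Q$.
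\end{thm}

\subsection{Tubes}
Let $\ep_0\le1$ be a Margulis constant. The set of points of $\HH$ moved less than $\ep_0$ by some non-trivial element of $\Gamma$ is a disjoint union of open round tubes. There is one tube $\TT_0(g)$, of radius $R_0(g)$, around the axis of each primitive element $g$ with $\ell(g)<\ep_0$. For the other primitive elements we set $R_0(g)=0$. The {\em depth} of a point is its distance from the complement of these tubes.

\begin{lem}
\label{lem:tubes}
Let $g$ be primitive and let $t\ge1$.
\begin{enumerate}
\item If $p\in\TT_0(g)$ has depth larger than $t$ and $d(p,\gamma p)\le t$, then $\gamma\in\langle g\rangle$. So a point moved at most $t$ by two non-commuting elements has depth at most $t$.
\item If $d(p,gp)\le t$, then $p$ is within $R_0(g)+t+C$ of the axis of $g$.
\item $\ell(g)\ge e^{-2R_0(g)}/C$.
\item Let $\TT$ be the tube of radius $R\ge1$ around the axis of $g$, and let $|\xi-\xi'|$ be the distance in the flat cylinder $\partial\TT$. For $0\le s\le R$, let $\xi_s$ be the point at distance $s$ from $\xi$ on the perpendicular to the axis. Then
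\[
d(\xi_s,\xi'_s)\le2e^{-s}|\xi-\xi'|,\qquad|\xi-\xi'|\le Ce^{s+d(\xi_s,\xi_s')}.
\]
The torus $\partial\TT/\langle g\rangle$ has area $\pi\ell(g)\sinh2R$, and the stable translation length of $g$ on $\partial\TT$ is $\ell(g)\cosh R$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Property (1)}. The point $\gamma p$ lies in $\TT_0(g)$, so $\gamma$ preserves this tube.

{\bf Property (2)}. In cylindrical coordinates $(h,z,\theta)$ the metric is $dh^2+\cosh^2h\,dz^2+\sinh^2h\,d\theta^2$. Two points at distance $h$ from the axis are at distance $d$ from each other, where
\begin{equation}
\label{eq:cyl}
\cosh d-1=\cosh^2h\,(\cosh\Delta z-1)+\sinh^2h\,(1-\cos\Delta\theta).
\end{equation}
Decreasing $h$ by $s$ multiplies the right side by at most $4e^{-2s}$. So if we can move $p$ towards the axis by $t+C$, we reach a point that $g$ moves less than $\ep_0$.

{\bf Property (3)}. In $\HH/\langle g\rangle$, the tube of radius $R_0(g)+1$ has volume $\pi\ell(g)\sinh^2(R_0(g)+1)$, and it contains an embedded ball of radius $\ep_0/2$.

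{\bf Property (4)}. The first inequality and the last two assertions follow from the form of the metric. For the second inequality, take $|\Delta\theta|\le\pi$, so that $|\xi-\xi'|\le e^R(|\Delta z|+|\Delta\theta|)$. Put $h=R-s$ and $d=d(\xi_s,\xi_s')$. If $h\ge1$, then \eqref{eq:cyl} gives $|\Delta z|+|\Delta\theta|\le Ce^{d/2-h}$. If $h<1$, use $|\Delta z|\le d$ and $e^R\le e^{s+1}$.
\end{proof}

\subsection{Displacement}
The first statement below is a hyperbolic version of Serre's lemma on trees (compare \cite{BF}).

\begin{lem}
\label{lem:displacement}
Let $t\ge1$.
\begin{enumerate}
\item If $u_1,\dots,u_n\in\Gamma$ satisfy $\ell(u_i)\le t$ and $\ell(u_iu_j)\le t$ for $i<j$, then some point is moved at most $t+C$ by all the $u_i$.
\item If $a,b\in\Gamma$ do not commute, the set of points moved at most $t$ by both has diameter at most $Ct$.
\item If $p$ has depth at most $t$, then at most $e^{Ct}$ elements of $\Gamma$ move $p$ at most $t$.
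\end{enumerate}
\end{lem}

\begin{proof}
In the upper half space, a matrix $(m_{ij})\in{\rm SL}_2(\mathbb C)$ moves the point at height $y$ above the origin by a distance $d$, where
\begin{equation}
\label{eq:matrix}
2\cosh d=|m_{11}|^2+|m_{22}|^2+y^{-2}|m_{12}|^2+y^2|m_{21}|^2.
\end{equation}

{\bf Property (1)}. A non-commuting pair $u_i,u_j$ is irreducible, so it is determined up to conjugacy by the traces of $u_i,u_j,u_iu_j$. Hence it is conjugate to
\[
\begin{pmatrix}{\rm tr}\,u_i&-1\\1&0\end{pmatrix},\qquad
\begin{pmatrix}0&\zeta\\-\zeta^{-1}&{\rm tr}\,u_j\end{pmatrix},
\]
where $\zeta$ is an eigenvalue of $u_iu_j$. By \eqref{eq:matrix} with $y=1$, some point is moved at most $t+2$ by both. The same is clear for a commuting pair. Thus the convex sets $\{p\,|\,d(p,u_ip)\le t+2\}$ intersect pairwise.

Fix a basepoint, take the set farthest from it, and let $p$ be the point of that set nearest to the basepoint. By thinness of triangles, $p$ is within a universal distance of all the sets.

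{\bf Property (2)}. Put two such points at heights $e^{h}$ and $e^{-h}$ above the origin. By \eqref{eq:matrix}, the diagonal entries of $a$ and $b$ are at most $2e^{t/2}$, and the others are at most $2e^{t/2-h}$. Diagonal matrices commute. So $k=[a,b]$, $aka^{-1}$, and $bkb^{-1}$ are within $Ce^{3t-h}$ of the identity.

If $h\ge3t+C$, these three elements move the point at height 1 less than $\ep_0$, so they commute. Then $a$ and $b$ preserve the axis of $k\neq1$. As $\Gamma$ is torsion-free, they commute, a contradiction.

{\bf Property (3)}. These elements move a point of depth zero by at most $3t$. The balls of radius $\ep_0/2$ around the orbit of that point are disjoint. Now compare volumes.
\end{proof}

\section{Effective a priori bounds}
\label{sec:apriori}

We come to the first ingredient of the proof of Theorem \ref{thm:A}.

\begin{thm}
\label{thm:apriori}
Let $\beta$ be a $K$-pivot for a pair of simple closed curves $(\alpha^-,\alpha^+)$. Suppose that the geodesic representatives of $\alpha^-$ and $\alpha^+$ in $Q$ are at distance more than 2 from $\beta^*$. Then
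\[
\ell(\beta)\le3\cdot10^5\,K^2(K+\chi).
\]
\end{thm}

\begin{cor}
\label{cor:apriori}
Let $\mu^\pm$ be any transverse measures on the ending laminations of $Q$. Every pivot for $(\mu^-,\mu^+)$ has length at most
\[
L=3\cdot10^5(2K_0)^2(2K_0+1)\chi^3.
\]
\end{cor}

\begin{proof}
Approximate $\mu^\pm$ projectively by simple closed curves $\alpha_n^\pm$. By Theorem \ref{thm:ends}, their geodesics are eventually far from $\beta^*$. By Lemma \ref{lem:open}, we can apply Theorem \ref{thm:apriori} with $K=2K_0\chi$.
\end{proof}

The rest of the section proves Theorem \ref{thm:apriori}. We keep the notation $n^\pm,\eta,k$ of Lemma \ref{lem:separation}.

\subsection{Surfaces and annuli}

\begin{lem}
\label{lem:annulus}
Let $\alpha$ be a simple closed curve with $n=i(\alpha,\beta)>0$. There are a map $f:S\to Q$, inducing the identity of $\Gamma$ and with $f(\beta)\subset\beta^*$, and a homotopy $a$ from $f(\alpha)$ to $\alpha^*$, with the following properties. The map $f$ consists of at most $8\chi$ geodesic triangles, and $a$ consists of at most $3n$. The remaining parts of their domains, which include $\alpha\cup\beta$, are mapped into finitely many geodesic segments. In particular,
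\[
{\rm Area}(f)\le8\pi\chi,\qquad{\rm Area}(a)\le3\pi n.
\]
\end{lem}

\begin{proof}
Let $A$ be a thin collar of $\beta$. The $n$ arcs of $\alpha-A$ fall into $b\le3\chi$ classes of parallel arcs. Enclose each class in a band.

Start with any map inducing the identity of $\Gamma$. By a homotopy, arrange that $A$ is mapped into $\beta^*$ and that the ends of all the bands are mapped to one point $o$. Arrange also that each band is mapped, through the projection to its core, to a geodesic loop at $o$, and that the arcs of $\partial A$ between the bands are mapped to geodesic segments.

The rest of $S$ has $4b$ corners and Euler characteristic $b-\chi$. Using only the corners as vertices, it is cut into $2b+2\chi\le8\chi$ triangles. Straighten them to obtain $f$.

The curve $f(\alpha)$ is a concatenation of $n$ geodesic loops and $n$ paths in $\beta^*$. Straighten the latter inside $\beta^*$. The resulting polygon is homotopic to $\alpha^*$ through an annulus made of $2n+1\le 3n$ geodesic triangles.
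\end{proof}

Let $f^\pm,a^\pm$ be the maps given by the lemma for $\alpha^\pm$. The lifts $\tilde f^\pm:\tilde S\to\HH$ are proper, because $\Gamma$ acts properly discontinuously. Likewise, the lifts of $a^\pm$ form a locally finite family of proper strips.

\subsection{Linking}
Let $\Delta\subset\HH$ be a totally geodesic round disk of radius 1, in general position with respect to all these objects. Define three counts:
\begin{itemize}
\item $I$ is the number of lifts of $\beta$ whose axis in $\HH$ meets $\Delta$;
\item $N^\pm$ is the number of points of $(\tilde f^\pm)^{-1}(\partial\Delta)$;
\item $M^\pm$ is the number of intersections of $\partial\Delta$ with all the lifts of $a^\pm$.
\end{itemize}

\begin{lem}
\label{lem:linking}
We have
\[
I\le\sum_\pm\left(kN^\pm+\frac{2k}{\eta n^\pm}M^\pm\right).
\]
\end{lem}

\begin{proof}
We may assume $I>0$. Then $\Delta$ meets no lift of the geodesic representatives of $\alpha^\pm$, because it has diameter 2.

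{\bf Linking numbers}. Give each point of $(\tilde f^\pm)^{-1}(\partial\Delta)$ its intersection sign, and let $m^\pm(H)$ be the sum of the signs of the points in $H\subset\tilde S$. Since $\tilde f^\pm$ is proper and $\partial\Delta$ bounds, we have $m^\pm(\tilde S)=0$. If $H$ is a half plane bounded by a lift $\lambda$ of $\beta$ or of $\alpha^\pm$, then $m^\pm(H)$ is, up to sign, the linking number of $\partial\Delta$ with the proper line $\tilde f^\pm(\lambda)$. This has two consequences.
\begin{enumerate}
\item[(a)] If $\lambda$ is a lift of $\beta$ whose axis meets $\Delta$, then $|m^+(H)|=|m^-(H)|=1$. Indeed, the axis crosses $\Delta$ exactly once.
\item[(b)] If $\lambda$ is a lift of $\alpha^\pm$, then $|m^\pm(H)|$ is at most the number of intersections of $\partial\Delta$ with the corresponding lift of $a^\pm$. Indeed, this strip joins $\tilde f^\pm(\lambda)$ to an axis that misses $\Delta$.
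\end{enumerate}

{\bf Matching}. For each sign, match the positive points with the negative ones so as to minimize the total distance in the tree $T_{\alpha^\pm}$. No edge is crossed in opposite directions by two pairs, since otherwise exchanging partners would decrease the total. So a lift of $\alpha^\pm$ bounding $H$ separates exactly $|m^\pm(H)|$ pairs. Let $d^\pm(p,q)$ be the number of lifts of $\alpha^\pm$ that separate $p$ from $q$. By (b),
\begin{equation}
\label{eq:matching}
\sum_{\text{pairs}}d^\pm(p,q)\le M^\pm.
\end{equation}
By (a), each of the lifts counted by $I$ separates at least one pair of each of the two matchings.

{\bf Types}. Fix an end of $T_\beta$. For an edge $\lambda$ of $T_\beta$, let $\lambda'$ be the edge reached from $\lambda$ after $k$ steps towards this end. Say that $\lambda$ has {\em type $\pm$} if more than $\eta n^\pm$ lifts of $\alpha^\pm$ separate $\lambda$ from $\lambda'$. By Lemma \ref{lem:separation}, every edge has at least one type.

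We bound the number of edges of type $+$ that separate two given points $p,q\in\tilde S$. The geodesic of $T_\beta$ between them is a union of two legs, each directed towards the chosen end. For all but the last $k$ edges $\lambda$ of a leg, the edge $\lambda'$ lies on the same leg. If such a $\lambda$ has type $+$, then the more than $\eta n^+$ lifts of $\alpha^+$ separating $\lambda$ from $\lambda'$ all separate $p$ from $q$. A given lift of $\alpha^+$ lies between $\lambda$ and $\lambda'$ for at most $k$ edges $\lambda$ of a leg. So the number of edges of type $+$ separating $p$ from $q$ is at most
\[
2k+\frac{2k}{\eta n^+}\,d^+(p,q).
\]

Sum this over the $N^+/2$ pairs of the matching for the sign $+$, and use \eqref{eq:matching}. We find that at most $kN^++2kM^+/(\eta n^+)$ of the lifts counted by $I$ have type $+$. The same argument applies to type $-$.
\end{proof}

\subsection{Averaging}
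We use Poincar\'e's kinematic formula (see \cite{How}). Let $G={\rm Isom}^+(\HH)$, with Haar measure $dg$. There is a constant $\omega>0$ such that, for every compact piece of curve $\kappa$ and of surface $\Sigma$ in $\HH$,
\[
\int_G\#(\kappa\cap g\Sigma)\,dg=\int_G\#(g\kappa\cap\Sigma)\,dg=\omega\,{\rm Length}(\kappa)\,{\rm Area}(\Sigma).
\]

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Fix a disk $\Delta$. For almost every $g$, the disk $g\Delta$ is in general position. The counts $I,N^\pm,M^\pm$ for $g\Delta$ are functions on $\Gamma\backslash G$. By unfolding and the kinematic formula, their integrals are
\[
\omega\,{\rm Area}(\Delta)\,\ell(\beta),\qquad
\omega\,{\rm Length}(\partial\Delta)\,{\rm Area}(f^\pm),\qquad
\omega\,{\rm Length}(\partial\Delta)\,{\rm Area}(a^\pm).
\]
We have ${\rm Length}(\partial\Delta)/{\rm Area}(\Delta)=\coth(1/2)<2.2$ and $k\le451K^2$. Integrating Lemma \ref{lem:linking} and using Lemma \ref{lem:annulus}, we get
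\[
\ell(\beta)\le2.2\cdot2\left(8\pi k\chi+\frac{6\pi k}\eta\right)=4.4\pi k\,(8\chi+42K)\le3\cdot10^5K^2(K+\chi).\qedhere
\]
\end{proof}

\section{Effective path lifting}
\label{sec:lift}

In this section we map $\G$ to $\HH$ and show that paths avoiding the deepest parts of the Margulis tubes lift to $\G$ with controlled length. From now on $\G$ and $\X$ are built from transverse measures on the ending laminations of $Q$.

\subsection{Placing the vertices}
By Corollary \ref{cor:apriori} and Lemma \ref{lem:displacement}(1), for every vertex $x$ of $\G$ there is a point $F(x)$ moved at most $L+C$ by the entries of $x$. Since $\Gamma$ acts freely on the vertices, we can choose $F$ to be equivariant.

\begin{lem}
\label{lem:place}
There is a universal multiple $D\ge L$ of $\chi^3$ with the following properties.
\begin{enumerate}
\item The elements of $B(x)$ move $F(x)$ at most $D$, and $F(x)$ has depth at most $D$.
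\item Adjacent vertices of $\G$ have images at distance at most $D$.
\item For $t\ge D$, at most $e^{Ct}$ vertices are mapped into any ball of radius $t$.
\item $d(F(x),F(y))\le CD\rho(x,y)$ for all $x,y$.
\end{enumerate}
\end{lem}

\begin{proof}
The elements of $B(x)$ move $F(x)$ at most $r(L+C)$. So (1) follows from Lemma \ref{lem:tubes}(1), and (2) from Lemma \ref{lem:displacement}(2).

If $F(x)$ is within $t$ of $p$, then $p$ has depth at most $2t$ and is moved at most $3t$ by the entries of $x$. So (3) follows from Lemma \ref{lem:displacement}(3).

By (2), we have $\ell\le D\ell_\G$. So the six entries of $x$ and $y$ satisfy the hypothesis of Lemma \ref{lem:displacement}(1) with $t=D\rho(x,y)$. By Lemma \ref{lem:displacement}(2), the resulting point is within $Ct$ of both $F(x)$ and $F(y)$. This proves (4).
\end{proof}

\begin{dfn}[Deep Tubes]
A primitive element $g$ is {\em deep} if $R_Q(g):=R_0(g)-3D$ is at least 1. In this case $\TT(g)$ is the open tube of radius $R_Q(g)$ around its axis. Let $X\subset\HH$ be the complement of all the tubes $\TT(g)$, with its path metric $d_X$. We set $\ell_X(\gamma)=\lim_n d_X(p,\gamma^np)/n$.
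\end{dfn}

The points of $\partial\TT(g)$ have depth $3D$. The ball of radius $D$ around any $F(x)$ consists of points of depth at most $2D$, so it lies in $X$. Here is the second ingredient of the proof of Theorem \ref{thm:A}. By a {\em label} we mean a vertex of $\G$ that occurs as a label in Lemma \ref{lem:labels}.

\begin{thm}
\label{thm:lift}
Let $\kappa$ be a rectifiable path in $X$ from $p$ to $q$. There are labels $x,y$ with
\[
d(F(x),p),\ d(F(y),q)=O(D),\qquad d_\G(x,y)\le e^{O(D)}\,(1+{\rm Length}(\kappa)).
\]
If $\kappa\subset\partial\TT(g)$, then $g$ is a pivot and we can take $x,y\in\V(g)$.
\end{thm}

\subsection{A map of degree one}
We define an equivariant continuous map $\Phi:\tilde\MM\to\HH$ in three stages.
\begin{itemize}
\item A vertex of $\tilde\MM_0$ with label $x$ is sent to $F(x)$. We extend over the simplices by taking barycenters in the hyperboloid model.
\item Let $\tilde U$ be a lifted solid torus with stabilizer $\langle g\rangle$. On a collar $\partial\tilde U\times[0,1]$, the map slides $\Phi|_{\partial\tilde U}$ along perpendiculars to the axis of $g$.
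\item The rest of $\tilde U$ is mapped into that axis, by any continuous $\langle g\rangle$-equivariant extension.
\end{itemize}
Displacement functions are convex. So, by Lemmas \ref{lem:labels}(2) and \ref{lem:place}(1), the element $g$ moves every point of $\Phi(\tilde U)$ at most $D$.

\begin{lem}
\label{lem:degree}
The map $\Phi$ is proper and has degree $\pm1$.
\end{lem}

\begin{proof}
It suffices to prove this for the quotient map $\MM\to Q$. Each point in the image of a solid torus lies on a loop of length at most $D$ representing its core. Each point in the image of a block lies on a loop of length at most $3D$ representing the first entry of a label. This entry is a curve of $P_j\cup P_{j+1}$, where $j$ is the index of that block or of an adjacent one.

Only finitely many conjugacy classes have loops of length at most $3D$ through a given compact set, and each curve belongs to finitely many $P_j$. Hence the images of only finitely many blocks and solid tori meet the compact set. So the map is proper.

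The image of $S\times[j,\infty)$ contains the geodesics of the curves of $P_i$ for all large $i$. By Proposition \ref{pro:path}(3) and Theorem \ref{thm:ends}, the positive end of $\MM$ is therefore sent to the positive end of $Q$. The same holds for the negative ends. A proper map from $S\times\RR$ to itself that is a homotopy equivalence and sends the two ends to distinct ends has degree $\pm1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}
A {\em cell} is a closed simplex $\sigma$ of $\tilde\MM_0$, or a product $\sigma\times[0,1]$ in a collar, where $\sigma$ is a boundary simplex. Its labels are those of the vertices of $\sigma$. Two cells that intersect have a label in common.

{\bf Labels are close}. We claim that if $\xi$ lies in a cell with a label $x$, and $\Phi(\xi)\in X$, then
\begin{equation}
\label{eq:close}
d(F(x),\Phi(\xi))=O(D).
\end{equation}
For a simplex, the distance is at most $D$. For a collar cell with core $g$, the point $\Phi(\xi)$ lies on the perpendicular from a point $p'$ to the axis of $g$, where $d(p',F(x))\le D$ and $d(p',gp')\le D$. By Lemma \ref{lem:tubes}(2), the point $p'$ is within $R_0(g)+D+C$ of the axis. On the other hand, points of $X$ are at distance at least $R_0(g)-3D-1$ from the axis. This proves the claim.

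Suppose moreover that $\Phi(\xi)\in\partial\TT(g)$. This point has depth $3D$, so the cell is a collar cell. Its core moves $\Phi(\xi)$ at most $D$, so by Lemma \ref{lem:tubes}(1) the core is $g^{\pm1}$. Thus $g$ is a pivot and all the labels of the cell lie in $\V(g)$.

{\bf Degree}. The axes of the cores of the lifted solid tori form a locally finite family of lines. By Lemma \ref{lem:tubes}(1), they are disjoint from the cylinders $\partial\TT(g)$. We perturb $\kappa$ slightly in $X$ so that it misses them. No perturbation is needed if $\kappa\subset\partial\TT(g)$.

The compact set $\Phi^{-1}(\kappa)$ is now covered by the finitely many cells that meet it. Let $A_1,\dots,A_m$ be the components of the union of these cells. Choose relatively compact open neighborhoods $O_i$ of the $A_i$ with disjoint closures. Then $\Phi(\partial O_i)$ is disjoint from $\kappa$. So the degree of $\Phi|_{O_i}$ over a point of $\kappa$ does not depend on the point. By Lemma \ref{lem:degree}, these degrees add up to $\pm1$, so one of them is not zero. The corresponding $A_i$ meets both $\Phi^{-1}(p)$ and $\Phi^{-1}(q)$.

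{\bf Counting}. By Lemma \ref{lem:labels}(1), the labels of the cells of $A_i$ span a connected subgraph of $\G$. By \eqref{eq:close}, it contains labels $x,y$ mapped within $O(D)$ of $p,q$, and all its vertices are mapped within $O(D)$ of $\kappa$. By Lemma \ref{lem:place}(3), it has at most $e^{O(D)}(1+{\rm Length}(\kappa))$ vertices. If $\kappa\subset\partial\TT(g)$, they all lie in $\V(g)$. This proves the theorem.\qed

\subsection{Length spectrum and distances}

\begin{cor}
\label{cor:spectrum}
For every $\gamma\in\Gamma$ we have
\[
\frac1D\,\ell_X(\gamma)\le\ell_\G(\gamma)\le e^{O(D)}\ell_X(\gamma).
\]
\end{cor}

\begin{proof}
The images of adjacent vertices are joined in $X$ by a segment of length at most $D$. This gives the first inequality.

For the second, fix $p\in X$ and apply Theorem \ref{thm:lift} to a shortest path from $p$ to $\gamma^np$. We obtain labels $x_n,y_n$ such that $x_n$ and $\gamma^{-n}y_n$ lie in a finite set of labels that does not depend on $n$. All labels lie in one component of $\G$, because $\tilde\MM_0$ is connected. So, for a fixed label $x$, the distance $d_\G(x,\gamma^nx)$ is at most $e^{O(D)}d_X(p,\gamma^np)$ plus a term independent of $n$. Divide by $n$ and let $n\to\infty$.
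\end{proof}

\begin{cor}
\label{cor:rho}
If $t\ge D$ and $d(F(x),F(y))\le t$, then $\rho(x,y)\le e^{Ct}$.
\end{cor}

\begin{proof}
Let $\gamma$ be the product of an entry of $x$ and an entry of $y$. It moves $F(x)$ at most $4t$. Distinct deep tubes are more than 1 apart, so the geodesic from $F(x)$ to $\gamma F(x)$ crosses at most $4t+1$ of them. By Lemma \ref{lem:tubes}(4), each crossing can be replaced by a path of length at most $Ce^{4t}$ on the boundary of the tube. Hence $\ell_X(\gamma)\le e^{Ct}$, and Corollary \ref{cor:spectrum} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}
\label{sec:proofA}

\subsection{Strategy}
Lemma \ref{lem:place}(4) and Corollary \ref{cor:rho} show that $\rho$ detects which vertices of $\G$ are mapped close to each other. It remains to deal with the tubes. We first check that the combinatorial radius $R(g)$ agrees with the actual one. We then extend $F$ radially and show that it is Lipschitz with dense image. Finally, we show that vertices with nearby images are close in $\X$. We write $a\asymp b$ if the ratio $a/b$ lies between $e^{-O(D)}$ and $e^{O(D)}$.

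For a deep element $g$, let $\pi$ be the nearest point projection from $X$ to $\partial\TT(g)$. It does not increase the length of paths. So, for all vertices $x,y$ of $\G$,
\begin{equation}
\label{eq:proj}
|\pi F(x)-\pi F(y)|\le D\,d_\G(x,y).
\end{equation}
If $g$ is any pivot and $x\in\V(g)$, then Lemmas \ref{lem:place}(1) and \ref{lem:tubes}(2) show that
\begin{equation}
\label{eq:radius}
\text{the distance from $F(x)$ to the axis of $g$ is $R_0(g)+O(D)$.}
\end{equation}
In particular $d(F(x),\pi F(x))=O(D)$ when $g$ is deep.

\subsection{The tube step}

\begin{lem}
\label{lem:radius}
There is $D_1=O(D)$ with the following property. If $g$ is deep, then it is a pivot and $|R(g)-R_Q(g)|\le D_1$. If $g$ is a pivot that is not deep, then $R(g)\le D_1$.
\end{lem}

\begin{proof}
{\bf Case $g$ not deep}. We have $R_0(g)<3D+1$ and $\ell(g)\le D$. By \eqref{eq:radius}, every $\langle g\rangle$-orbit in $\V(g)$ has a representative mapped into a fixed ball of radius $O(D)$. So $N(g)\le e^{O(D)}$ by Lemma \ref{lem:place}(3). By Lemma \ref{lem:tubes}(3), we have $\ell_\G(g)\ge\ell(g)/D\ge e^{-O(D)}$. Hence $R(g)=O(D)$.

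{\bf Case $g$ deep}. By Theorem \ref{thm:lift}, the element $g$ is a pivot. Write $R=R_Q(g)$ and $\ell=\ell(g)$. It suffices to prove that
\begin{equation}
\label{eq:two}
\ell_\G(g)\asymp\ell e^R,\qquad N(g)\asymp\ell e^{2R}.
\end{equation}
By \eqref{eq:proj}, we have $\ell\cosh R\le D\ell_\G(g)$. Since $\ell_X(g)\le\ell\cosh R$, Corollary \ref{cor:spectrum} gives the opposite bound. This is the first estimate.

By Theorem \ref{thm:lift}, applied to constant paths, the cylinder $\partial\TT(g)$ is covered by balls of radius $O(D)$ centered at the points $F(x)$ with $x\in\V(g)$. By Lemma \ref{lem:tubes}(4), each ball meets the cylinder in a set of flat diameter, and hence of area, at most $e^{O(D)}$. So $\pi\ell\sinh2R\le e^{O(D)}N(g)$.

Conversely, the flat torus $\partial\TT_0(g)/\langle g\rangle$ has area at most $e^{O(D)}\ell e^{2R}$ and no essential loop shorter than $\ep_0$. So it is covered by at most $e^{O(D)}\ell e^{2R}$ disks of radius 1. By \eqref{eq:radius}, every $F(x)$ with $x\in\V(g)$ is within $O(D)$ of a lift of one of their centers. Lemma \ref{lem:place}(3) now gives $N(g)\le e^{O(D)}\ell e^{2R}$.
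\end{proof}

\subsection{The Lipschitz step}
We extend $F$ to $\X$. Let $s\ge1$. If $g$ is not deep, we set $F(x,g,s)=F(x)$. If $g$ is deep, we set, in the notation of Lemma \ref{lem:tubes}(4),
\[
F(x,g,s)=(\pi F(x))_{\min\{s,R_Q(g)\}}.
\]
This is the point nearest to $F(x)$ in the closed tube of radius $\max\{R_Q(g)-s,0\}$. The extension is equivariant, and $d(F(x,g,s),F(x))\le s+O(D)$.

\begin{lem}
\label{lem:lipschitz}
The map $F:\X\to\HH$ is $e^{O(D)}$-Lipschitz, and its image is $D_2$-dense for some $D_2=O(D)$.
\end{lem}

\begin{proof}
The endpoints of an edge between consecutive levels are mapped $O(D)$ apart. Consider an edge of length $\delta_s(x,y)$, and let $d$ be the distance between the images of its endpoints. Projections to convex sets are 1-Lipschitz, so $d\le d(F(x),F(y))$. By Lemma \ref{lem:place}, this gives $d\le CD\rho(x,y)$ and $d\le D\,d_\G(x,y)$.

It remains to see that $d\le e^{O(D)-s}d_\G(x,y)$. If $s=0$ or $g$ is not deep, this holds because $s\le D_1$. If $g$ is deep and $s\ge1$, then $\min\{s,R_Q(g)\}\ge s-D_1$. So Lemma \ref{lem:tubes}(4) and \eqref{eq:proj} give $d\le2De^{D_1-s}d_\G(x,y)$.

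By Theorem \ref{thm:lift}, every point of $X$ is within $O(D)$ of the image. Any other point has the form $\xi_t$, with $\xi\in\partial\TT(g)$ and $t\le R_Q(g)$. Choose $x\in\V(g)$ with $d(F(x),\xi)=O(D)$, and let $s=\lfloor\min\{t,R(g)\}\rfloor$. By Lemma \ref{lem:radius}, we have $|s-t|\le D_1+1$. So $F(x,g,s)$ is within $O(D)$ of $\xi_t$.
\end{proof}

\subsection{The injectivity step}

\begin{lem}
\label{lem:injective}
If two vertices $\mathbf x,\mathbf y$ of $\X$ satisfy $d(F(\mathbf x),F(\mathbf y))\le2D_2+1$, then $d_\X(\mathbf x,\mathbf y)\le e^{O(D)}$.
\end{lem}

\begin{proof}
Write $\mathbf x=(x,g,s)$ and $\mathbf y=(y,g',s')$, with $s\ge s'$.

{\bf Case $s\le D_1+2D_2+1$}. The vertices $\mathbf x,\mathbf y$ are within $O(D)$ of $x,y$ in $\X$, and $d(F(x),F(y))=O(D)$. By Corollary \ref{cor:rho}, the edge between $x$ and $y$ has length at most $e^{O(D)}$.

{\bf Case $s>D_1+2D_2+1$}. By Lemma \ref{lem:radius}, the element $g$ is deep and $F(\mathbf x)$ lies in $\TT(g)$, at distance more than $2D_2+1$ from the boundary. So $F(\mathbf y)\in\TT(g)$. This forces $g'=g^{\pm1}$ and $s-s'=O(D)$. At a cost of $O(D)$, both in $\X$ and in $\HH$, we may replace $\mathbf y$ with $(y,g,s)$. Lemma \ref{lem:tubes}(4) then gives
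\[
|\pi F(x)-\pi F(y)|\le e^{s+O(D)}.
\]
Apply Theorem \ref{thm:lift} to a shortest path in $\partial\TT(g)$ between these two points. We get $x',y'\in\V(g)$ with
\[
d(F(x),F(x')),\ d(F(y),F(y'))=O(D),\qquad d_\G(x',y')\le e^{s+O(D)}.
\]
The last bound gives $\delta_s(x',y')\le e^{O(D)}$. By Corollary \ref{cor:rho}, the same bound holds for $\delta_s(x,x')$ and $\delta_s(y',y)$. These three edges join $(x,g,s)$ to $(y,g,s)$.
\end{proof}

\subsection{Assembling the constants}
Let $\mathbf x,\mathbf y$ be any vertices of $\X$. Cut the geodesic from $F(\mathbf x)$ to $F(\mathbf y)$ into at most $d(F(\mathbf x),F(\mathbf y))+1$ segments of length at most 1. For each interior subdivision point, choose a vertex mapped within $D_2$ of it. Applying Lemma \ref{lem:injective} to consecutive vertices gives
\[
d_\X(\mathbf x,\mathbf y)\le e^{O(D)}\bigl(d(F(\mathbf x),F(\mathbf y))+1\bigr).
\]
Lemma \ref{lem:lipschitz} gives the opposite inequality and the density. The number $D$ is a universal multiple of $\chi^3$, determined by $K_0$, $r$, and $\ep_0$. So all three estimates hold with $E=\exp(c\chi^3)$ for a universal $c$. The estimate for lengths follows by taking $\mathbf y=\gamma^n\mathbf x$ and letting $n\to\infty$. This proves Theorem \ref{thm:A}.\qed

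\begin{remark}
By Lemma \ref{lem:tubes}(3), every primitive element shorter than $e^{-CD}$ is deep, hence a pivot. By \eqref{eq:two}, its length is $\ell_Q(g)\asymp\ell_\G(g)^2/N(g)$.
\end{remark}

\begin{proof}[Proof of the Corollary]
Let $Q,Q'$ have the same ending laminations, and use the same measures $\mu^\pm$ for both. Theorem \ref{thm:A} gives two equivariant quasi-isometries $F,F':\X\to\HH$. The composition of $F'$ with a coarse inverse of $F$ is a quasi-isometry of $\HH$ that intertwines the two actions of $\Gamma$ up to bounded error. Its boundary map is a quasiconformal conjugacy between them. The limit sets are the whole sphere. By Sullivan's theorem \cite{Sul}, the limit set of a finitely generated Kleinian group supports no invariant measurable line field. So the conjugacy is a M\"obius transformation, and it induces the required isometry.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}
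\label{sec:proofB}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $Q$ be the cover of $M$ corresponding to $\Gamma=\pi_1(S)$. It is doubly degenerate, and its ending laminations are the invariant laminations of the monodromy \cite{Thu2}. Conjugation by $\psi\in\pi_1(M)$ acts on $\Gamma$ as a power of the monodromy, up to inner automorphisms, and so it rescales $\mu^-$ and $\mu^+$. Hence it preserves the set of pivots. Thus $\pi_1(M)$ acts by isometries on $\G$ and on $\X$.

For a vertex $x$ of $\G$, both $F(\psi x)$ and $\psi F(x)$ are moved at most $D$ by the entries of $\psi x$. By Lemma \ref{lem:displacement}(2), they are $O(D)$ apart. The isometry $\psi$ permutes the deep tubes, and on the other vertices $F$ is defined by nearest point projections. Hence
\[
d(F(\psi\mathbf x),\psi F(\mathbf x))=O(D)\qquad\text{for all }\mathbf x\in\X,\ \psi\in\pi_1(M).
\]
Combined with Theorem \ref{thm:A}, this gives the estimates for lengths and diameters, after increasing $c$.

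Since $M$ is compact, every $\pi_1(M)$-orbit of vertices of $\G$ has a representative mapped into a fixed ball. By Lemma \ref{lem:place}(3), there are finitely many such orbits. Each vertex $x$ of $\G$ gives finitely many vertices $(x,g,s)$, because $B(x)$ is finite and each $R(g)$ is finite. So $\X/\pi_1(M)$ has finitely many vertices.
\end{proof}

\end{document}
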